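\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\PP{\mathbb P}
\def\A{\mathbb A}
\def\ZZ{\mathbb Z}
\def\Gm{\mathbb G_{\mathrm m}}
\def\CH{\mathrm{CH}}
\def\ini{\mathrm{in}}
\def\ord{\mathrm{ord}}
\def\bd{\mathbf d}

\title[The rationality threshold for quadric bundles]{\bf The rationality threshold for quadric bundles in all degrees at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We locate, up to a factor $3\sqrt d$ and uniformly in $m$ and $d\geq 3$, the rank at which a very general quadric bundle of degree $d$ over $\PP^m$ passes from stably irrational to rational. If $d/m$ tends to $\gamma\leq 1/2$, this rank is $2^{H(\gamma)m+o(m)}$, where $H$ is the binary entropy. The result holds for bundles of mixed type and in every characteristic. In rank $2^m$ it gives the least discriminant degree of a stably irrational type up to an additive error $2(m+1)$.
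\end{abstract}
\maketitle

\section{Introduction}
Let $X\to\PP^m$ be a quadric bundle over an algebraically closed field, given by a quadratic form of rank $n+1$ whose coefficients are forms of degree $d$. If the generic fiber is smooth and has a rational point, then $X$ is rational. There are two classical reasons for such a point to exist. One is the theorem of Tsen and Lang \cite{Lang}, which applies when $n\geq 2^m$. The other is a constant section, which exists when $n\geq\binom{m+d}{d}$.

Results in the opposite direction come from the specialization method of Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}. Conic bundles and quadric surface bundles over the plane were treated by Hassett--Kresch--Tschinkel \cite{HKT}, Hassett--Pirutka--Tschinkel \cite{HPT} and Schreieder \cite{S0}. Schreieder \cite{S1} then showed that the Tsen--Lang bound is optimal when the degree is large with respect to $m$. Smaller degrees were reached by Lange--Zhang \cite{LZ} and Fiammengo--L\"uders \cite{FL}. Recently, Hotchkiss \cite{Hot} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} found obstructions for hypersurfaces whose degree does not grow with the dimension. Liang and Xu \cite{LX} extended them to products of projective spaces in every characteristic. Their results include the case $n=m$, $d\geq 3$.

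We consider the problem of finding, for given $m$ and $d$, the value of $n$ at which a very general $X$ becomes stably rational. Call it $t(m,d)$; the precise definition is in Section \ref{statements}. We prove that, for all $m\geq2$ and $d\geq 3$,
$$\sum_{j\leq d}\binom mj\ \leq\ t(m,d)\ \leq\ 3\sqrt d\,\sum_{j\leq d}\binom mj .$$
This determines $\log t(m,d)$ asymptotically, whatever the relative size of $d$ and $m$. When $d/m$ tends to a limit in $(0,1/2)$, both classical bounds are too large by an exponential factor. We do not obtain the exact value of $t(m,d)$ for $d<m$, and our irrationality result covers neither $d\leq2$ nor $n<m$.

The upper bound comes from Tsen's count of coefficients, applied to sections of a suitable finite degree. That degree is selected by a generating function, as in Chernoff's estimate of a binomial tail. The lower bound follows Schreieder's use of subforms of a Pfister form \cite{S2,S3}, in the affine setting of Lange--Schreieder \cite{LS}. The fact that coefficients of degree three suffice to control a symbol of any length is due to Hotchkiss \cite{Hot}. Rescaling the normal directions of a toric subvariety is the device used in \cite{BBPZ}, and a convex-geometric criterion valid in all characteristics is given in \cite{LX}. Our equation is simple enough to be handled by Weil reciprocity alone.

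Section \ref{prelim} fixes the notation and recalls what we need on zero-cycles and symbols. The results are stated in Section \ref{statements}. Section \ref{sections} proves the rationality statements, Section \ref{obstruction} constructs the obstruction, and Section \ref{proofs} completes the proofs.

\section{Preliminaries}\label{prelim}
Throughout, $k$ is an uncountable algebraically closed field of any characteristic, and $m,n\geq2$.

\subsection{Quadric bundles of a given type}\label{types}
As in \cite{S1}, a {\it type} is a sequence $\bd=(d_0\leq\dots\leq d_n)$ of positive integers of the same parity. A {\it quadric bundle of type $\bd$} over $\PP^m$ is a hypersurface
\begin{equation}\label{bundle}
X:\quad\sum_{0\leq i\leq j\leq n}a_{ij}(x)\,y_iy_j=0,\qquad \deg a_{ij}=\frac{d_i+d_j}{2},
\end{equation}
in the bundle of lines of $\bigoplus_i\mathcal O_{\PP^m}(-\lfloor d_i/2\rfloor)$. Flatness over $\PP^m$ is not required. The {\it rank} is $n+1$ and the {\it discriminant degree} is $|\bd|=\sum_i d_i$. The bundles of type $(d,\dots,d)$ are the hypersurfaces of bidegree $(d,2)$ in $\PP^m\times\PP^n$. Over the chart $x_0=1$, we view $X$ as a hypersurface in $\A^m\times\PP^n$. The $a_{ij}$ are then arbitrary polynomials in $x_1,\dots,x_m$ of degree at most $(d_i+d_j)/2$.

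At a point where $y_i\neq0$, the sections $a(x)y_i^2$ and $a(x)y_iy_j$ span the space of $1$-jets. By the usual dimension count, a general $X$ is therefore smooth. It is connected because its fibers are. Its generic fiber is a smooth quadric, since this condition is open and holds for a suitable choice of constants $a_{ij}$ on the chart $x_0=1$. We call $X$ {\it very general} if the coefficients of the $a_{ij}$ are algebraically independent over the prime field.

\subsection{Zero-cycles}\label{cycles}
A smooth projective variety $X$ over a field $K$ has a {\it decomposition of the diagonal} if $[\Delta_X]=[X\times z]+[\Gamma]$ in $\CH_{\dim X}(X\times X)$, where $z$ is a zero-cycle and $\Gamma$ does not dominate the first factor. In that case $\deg:\CH_0(X_E)\to\ZZ$ is an isomorphism for every field extension $E/K$. Retract rational varieties, and in particular stably rational ones, have such a decomposition. For these facts see \cite[Section 1]{CTP}.

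By spreading out and specializing, the existence of a decomposition is unchanged under extension of algebraically closed ground fields. Hence it holds for one very general bundle of type $\bd$ if and only if it holds for all of them, over all algebraically closed fields of the same characteristic.

Let $\mathcal U$ be a separated scheme of finite type over a discrete valuation ring with fraction field $E$ and residue field $L$. There is a specialization homomorphism $\CH_0(\mathcal U_E)\to\CH_0(\mathcal U_L)$, which sends the generic point of a section to its closed point \cite[Section 20.3]{Ful}. Properness is not needed.

\subsection{Symbols}
For a field $E$, write $k_r(E)=K_r^M(E)/2$ for Milnor $K$-theory modulo $2$. In all our fields $-1$ is a square, so $\{a,a\}=\{a,-1\}=0$. A discrete valuation $\nu$ with uniformizer $\pi$ and residue field $\kappa$ has a residue map $\partial_\nu:k_{r+1}(E)\to k_r(\kappa)$. It kills symbols of units, and it sends $\{\pi,u_1,\dots,u_r\}$ to $\{\bar u_1,\dots,\bar u_r\}$ for units $u_i$. If $C$ is a regular proper integral curve over a field $L$, Weil reciprocity \cite[Theorem 1.4 and Proposition 2.2]{Ro} states that
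\begin{equation}\label{weil}
\sum_{P\in C}N_{\kappa(P)/L}\,\partial_P(\beta)=0\qquad\text{for all }\beta\in k_{r+1}(L(C)).
\end{equation}

For $I\subset\{1,\dots,r\}$ put $x_I=\prod_{i\in I}x_i$. The next lemma is classical (see \cite{EL}, and \cite{S3} for all characteristics). We include the short proof.

\begin{lemma}\label{pfister}
Let $x_1,\dots,x_r\in E^\times$ and put $\varphi_r(w)=\sum_{I}x_Iw_I^2$.
\begin{itemize}
\item[(i)] If $\varphi_r$ has a nontrivial zero over $E$, then $\{x_1,\dots,x_r\}=0$.
\item[(ii)] If $c=\varphi_r(w)\neq0$, then $\{x_1,\dots,x_r,c\}=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Both claims are clear for $r=0$. For $r\geq1$, put $\sigma=\{x_1,\dots,x_{r-1}\}$ and write $\varphi_r(w)=a+x_rb$, where $a$ and $b$ are values of $\varphi_{r-1}$. By induction, $\sigma\{a\}=0$ if $a\neq0$, and $\sigma\{b\}=0$ if $b\neq0$.

(i) If $a=b=0$, then $\varphi_{r-1}$ has a nontrivial zero and $\sigma=0$. Otherwise $a$ and $b$ are both nonzero and $x_r=-a/b$, so $\sigma\{x_r\}=0$.

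(ii) This is immediate if $ab=0$. Otherwise the Steinberg relation gives $\{a/c,x_rb/c\}=0$. Multiplying by $\sigma$, we get $0=\sigma\{c,x_rc\}=\sigma\{c,x_r\}$.
\end{proof}

\section{Statement of the results}\label{statements}
\subsection{Bundles of arbitrary type}
For an integer $w\geq1$ and a type $\bd$, set
$$S(m,w)=\sum_{j=0}^{w}\binom mj,\qquad N_{\bd}(w)=\#\{i\mid d_i\leq w\}.$$

\begin{theorem}\label{main}
Let $n\geq m\geq2$, let $\bd$ be a type with $d_0\geq3$, and let $X$ be a very general quadric bundle of type $\bd$ over $\PP^m_k$.
\begin{itemize}
\item[(i)] If $N_{\bd}(w)\leq S(m,w)$ for every $w$, then $X$ has no decomposition of the diagonal. In particular, it is neither stably rational nor retract rational.
\item[(ii)] If $N_{\bd}(w)>3\sqrt w\,S(m,w)$ for some $w$, then $X$ is rational.
\end{itemize}
\end{theorem}

\subsection{Hypersurfaces of bidegree $(d,2)$}
Let $t(m,d)$ be the least $n\geq m$ for which a very general hypersurface of bidegree $(d,2)$ in $\PP^m\times\PP^n$ is stably rational. Put $H(\gamma)=-\gamma\log_2\gamma-(1-\gamma)\log_2(1-\gamma)$.

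\begin{corollary}\label{entropy}
For $m\geq2$ and $d\geq3$, we have
$$S(m,d)\leq t(m,d)\leq3\sqrt d\,S(m,d).$$
Consequently $\log t(m,d)/\log S(m,d)\to1$ as $m\to\infty$, uniformly in $d\geq3$. If moreover $d/m\to\gamma$, then
$$\frac1m\log_2t(m,d)\longrightarrow H\big(\min(\gamma,1/2)\big).$$
The same holds if stable rationality is replaced by rationality, by retract rationality, or by the existence of a decomposition of the diagonal.
\end{corollary}

For $\gamma=1/4$ the limit is about $0.811$. Constant sections give only the upper bound $0.902\ldots$, and the Tsen--Lang theorem gives $1$.

\subsection{Bundles of rank $2^m$}
This is the largest rank left open by the Tsen--Lang theorem. Here the two halves of the argument differ only by a term linear in $m$.

\begin{corollary}\label{disc}
Consider types of rank $2^m$ over $\PP^m$.
\begin{itemize}
\item[(i)] If $|\bd|<(m+1)2^{m-1}$, then a very general bundle of type $\bd$ is rational.
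\item[(ii)] There is a type with $|\bd|=(m+1)(2^{m-1}+2)$ whose very general member has no decomposition of the diagonal.
\end{itemize}
\end{corollary}

\section{Sections of intermediate degree}\label{sections}
In this section $X$ is any integral bundle \eqref{bundle} with smooth generic fiber. It is rational as soon as the form \eqref{bundle} has a nontrivial zero over $k(x_1,\dots,x_m)$. Let $h(e)=\binom{m+e}{m}$ be the dimension of the space of polynomials of degree at most $e$ in $x_1,\dots,x_m$.

\subsection{Counting coefficients}
\begin{lemma}\label{count}
The variety $X$ is rational in each of the following cases.
\begin{itemize}
\item[(i)] $N_{\bd}(w)\,h(e)>h(2e+w)$ for some $w\geq1$ and $e\geq0$.
\item[(ii)] $\sum_ih\big((D-d_i)/2\big)>h(D)$ for some $D\geq d_n$ of the same parity as the $d_i$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (i), put $y_i=0$ if $d_i>w$, and let the other $y_i$ be polynomials of degree at most $e$ with unknown coefficients. The left side of \eqref{bundle} then has degree at most $2e+w$. In case (ii), let $y_i$ have degree at most $(D-d_i)/2$. The left side then has degree at most $D$. In both cases its vanishing is a system of homogeneous equations with more unknowns than equations, so it has a nonzero solution over $k$.
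\end{proof}

\subsection{The choice of the degree}
\begin{proposition}\label{choice}Let $N$ and $w$ be positive integers such that $Nh(e)\leq h(2e+w)$ for all $e\geq0$. Then $N\leq 2^m$ and $N\leq3\sqrt w\,S(m,w)$.
\end{proposition}

\begin{proof}
Letting $e\to\infty$ gives $N\leq2^m$. Put $M=m+1$. If $2w\geq M$, then $S(m,w)\geq2^{m-1}$ and we are done.

Assume $2w<M$. For $0<z<1$ we have $\sum_eh(e)z^e=(1-z)^{-M}$. Multiply the hypothesis by $z^{2e}$ and sum over $e$. This gives
$$\frac{N}{(1-z^2)^{M}}\leq z^{-w}\sum_{e\geq0}h(2e+w)z^{2e+w}\leq\frac{z^{-w}}{(1-z)^{M}},$$
that is, $N\leq z^{-w}(1+z)^M$. Taking $z=w/(M-w)$, we find
$$N\leq\frac{M^M}{w^w(M-w)^{M-w}}.$$
Stirling's formula reads $r!=\sqrt{2\pi r}\,r^r\exp(-r+\theta_r)$ with $0<\theta_r<1/(12r)$. It bounds the right side by
$$\exp(1/6)\sqrt{\frac{2\pi w(M-w)}{M}}\,\binom Mw\leq3\sqrt w\binom Mw .$$
Finally, $\binom Mw=\binom mw+\binom m{w-1}\leq S(m,w)$.
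\end{proof}

\begin{proposition}\label{top}
If $n+1=2^m$ and $|\bd|<(m+1)2^{m-1}$, then $X$ is rational.
\end{proposition}

\begin{proof}
We have $m!\,h(e)=e^m+\frac{m(m+1)}2e^{m-1}+O(e^{m-2})$. Hence, as $D\to\infty$,
$$m!\Big(\sum_ih\Big(\frac{D-d_i}2\Big)-h(D)\Big)=m\Big(\frac{m+1}2-\frac{|\bd|}{2^m}\Big)D^{m-1}+O(D^{m-2}).$$
The leading coefficient is positive, so Lemma \ref{count}(ii) applies.
\end{proof}

\section{A homomorphism on zero-cycles}\label{obstruction}
\subsection{The reference variety}\label{reference}
Let $k_0$ be an algebraically closed field, let $\tau$ be an indeterminate, and let $k_1$ be an algebraic closure of $k_0(\tau)$. Suppose $n\geq m$. Let $I_1,\dots,I_n$ be distinct nonempty subsets of $\{1,\dots,m\}$, with $I_j=\{j\}$ for $j\leq m$. Put
$$g=x_1+\frac{x_2}{x_1}+\dots+\frac{x_m}{x_{m-1}}+\frac1{x_m}.$$
The product of the $m+1$ monomials of $g$ is $1$. Since $m\geq2$, their exponents are pairwise distinct modulo $2$. Let $U\subset\Gm^m\times\A^n$ be the affine $k_1$-scheme
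\begin{equation}\label{U}
g(x)^2+\sum_{j=1}^nx_{I_j}v_j^2+\tau x_1v_1=0 .
\end{equation}
The aim of this section is the following result.

\begin{proposition}\label{nonzero}
There are a field $L\supset k_1$ and a point $p\in U(L)$ such that the derivative of \eqref{U} with respect to $v_1$ does not vanish at $p$, and $[p]\neq0$ in $\CH_0(U_L)$.
\end{proposition}

\subsection{Points at infinity}
\begin{lemma}\label{boundary}
Let $E\supset k_1$ be a field with a discrete valuation $\nu$ that is trivial on $k_1$, and let $(x,v)\in U(E)$. Suppose that $\nu(x_i)\neq0$ for some $i$, or that $\nu(v_j)<0$ for some $j$. Then $\partial_\nu\{f,x_1,\dots,x_m\}=0$ for all $f\in E^\times$.
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer and $\kappa$ the residue field. Define a homomorphism $\ini:E^\times\to\kappa(T)^\times$ by $\ini(u\pi^r)=\bar uT^r$ for units $u$. Then
$$\partial_\nu\{f_0,\dots,f_m\}=\partial_T\{\ini f_0,\dots,\ini f_m\}.$$
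Indeed, by multilinearity it suffices to check this when each $f_i$ is a unit or equals $\pi$, and there it is clear. So it is enough to prove that $\{\ini x_1,\dots,\ini x_m\}=0$ in $k_m(\kappa(T))$. Suppose that this symbol is nonzero.

Let $b_1,\dots,b_r\in\ZZ^m$ be distinct modulo $2$, and let $w_1,\dots,w_r\in E$. Then
\begin{equation}\label{nocancel}
\nu\Big(\sum_ix^{b_i}w_i^2\Big)=\min_i\nu\big(x^{b_i}w_i^2\big).
\end{equation}
Otherwise the images under $\ini$ of the terms of least valuation would add up to zero. After absorbing even powers into the squares, this would contradict Lemma \ref{pfister}(i).

By \eqref{nocancel}, the number $\mu=\nu(g)$ is the least valuation of a monomial of $g$. In particular, $\nu(x_1)\geq\mu$. As the product of these monomials is $1$, we have $\mu\leq0$, with equality only if all the $x_i$ are units. Set
$$\lambda=\min\big\{2\mu,\ \nu(x_{I_1}v_1^2),\dots,\nu(x_{I_n}v_n^2)\big\}.$$
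The hypothesis on $(x,v)$ gives $\lambda<0$. The sets $\emptyset,I_1,\dots,I_n$ are distinct, so \eqref{U} and \eqref{nocancel} give $\nu(x_1v_1)=\lambda$. Therefore
$$2\lambda=\nu(x_1)+\nu(x_1v_1^2)\geq\mu+\lambda\geq\tfrac32\lambda .$$
This contradicts $\lambda<0$.
\end{proof}

\begin{corollary}\label{Phi}
For every field $L\supset k_1$, there is a homomorphism
$$\Phi:\CH_0(U_L)\to k_m(L),\qquad [Q]\mapsto N_{\kappa(Q)/L}\{x_1(Q),\dots,x_m(Q)\}.$$
\end{corollary}

\begin{proof}
Let $C\subset U_L$ be a closed integral curve and let $f\in L(C)^\times$. Let $\widetilde C$ be the normalization of $C$, and let $\overline C\supset\widetilde C$ be the regular proper model. A point $P$ of $\overline C$ lies in $\widetilde C$ exactly when all the $x_i^{\pm1}$ and $v_j$ are regular at $P$. At such a point,
$$\partial_P\{f,x_1,\dots,x_m\}=\ord_P(f)\,\{x_1(P),\dots,x_m(P)\}.$$
At the other points the residue vanishes by Lemma \ref{boundary}. The divisor of $f$ on $C$ is the pushforward of its divisor on $\widetilde C$. Thus \eqref{weil} and the projection formula for norms give $\Phi(\mathrm{div}f)=0$.
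\end{proof}

This is a version, for an open variety, of Merkurjev's pairing \cite{Me}.

\subsection{Proof of Proposition \ref{nonzero}}
As in \cite[Section 6]{S2}, we use a value of the parameter at which the quadric acquires a point. Extend to $k_1$ the valuation of $k_0(\tau)$ at $\tau=\infty$, and give $k_1(x)=k_1(x_1,\dots,x_m)$ the Gauss valuation. Its residue field is $k_0(x)$. The equation
$$u^2+u+\frac{g^2}{\tau^2x_1}=0$$
reduces to $u^2+u=0$. So it has a root $u$ of positive valuation in the henselization of $k_0(\tau,x)$, which we regard as a subfield of the henselization of $k_1(x)$. Put $L=k_1(x,u)$ and
$$p=(x_1,\dots,x_m;\ \tau u,0,\dots,0)\in U(L).$$
The derivative of \eqref{U} with respect to $v_1$ at $p$ is $\tau x_1(2u+1)\neq0$.

We have $\Phi([p])=\{x_1,\dots,x_m\}\in k_m(L)$. If this symbol were zero, it would already be zero over $k'(x,u)$ for some finite extension $k'\subset k_1$ of $k_0(\tau)$. That field lies in the henselization of $k'(x)$, so it is discretely valued with residue field $k_0(x)$. Multiplying by a uniformizer and taking the residue, we would get $\{x_1,\dots,x_m\}=0$ over $k_0(x)$. But the iterated residue of this symbol along $x_1=0,\dots,x_m=0$ is $1\in\ZZ/2$. Hence $\Phi([p])\neq0$. \qed

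\section{Proof of Theorem \ref{main} and of its corollaries}\label{proofs}
Theorem \ref{main}(ii) follows from Lemma \ref{count}(i) and Proposition \ref{choice}. We turn to part (i).

\subsection{The degeneration}
List the subsets of $\{1,\dots,m\}$ in order of nondecreasing size as $I_0,I_1,\dots$, with $I_0=\emptyset$ and $I_j=\{j\}$ for $1\leq j\leq m$. For $j\leq n$, the hypothesis gives
$$j+1\leq N_{\bd}(d_j)\leq S(m,d_j).$$
Hence $I_j$ is defined and $|I_j|\leq d_j$.

Let $k_0=k$, and let $k_1$ and $U$ be as in Subsection \ref{reference}. Let $F(x,y)$ be the equation of our very general $X$ over the chart $x_0=1$. Put
$$G=x_1y_0+x_2y_1+\dots+x_my_{m-1}+y_m .$$
Over $R=k_1[[s]]$, consider the quadratic form
\begin{align*}
F_s={}&\sum_{j=1}^mx_j(x_jy_j-y_0)^2+\sum_{j=m+1}^nx_{I_j}y_j^2\\
&+s\,\tau x_1y_0(x_1y_1-y_0)+s^2G^2+s^3F .
\end{align*}
In the second sum, the coefficient of $y_j^2$ has degree $|I_j|\leq d_j$. The first sum and the terms in $s$ and $s^2$ have degree at most $3\leq d_0$ in $x$. Thus $F_s$ defines a bundle $X_s$ of type $\bd$ over $K=k_1((s))$. The coefficients of $F$ remain algebraically independent over the field generated by $s$ and $\tau$. Hence the coefficients of $F_s$ are algebraically independent over the prime field, and $X_s$ is very general.

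Now substitute
\begin{equation}\label{subst}
y_0=1,\qquad y_j=\frac{1+sv_j}{x_j}\quad(1\leq j\leq m),\qquad y_j=sv_j\quad(j>m).
\end{equation}
Then $G\equiv g$ modulo $s$. Moreover, $s^{-2}F_s$ lies in $R[x^{\pm1},v]$ and
$$s^{-2}F_s\equiv g^2+\sum_{j=1}^nx_{I_j}v_j^2+\tau x_1v_1\pmod s .$$
Let $\mathcal U\subset(\Gm^m\times\A^n)_R$ be the zero scheme of $s^{-2}F_s$. Its special fiber is $U$. The substitution \eqref{subst} is invertible over $K$, so the generic fiber of $\mathcal U$ is the open subset $X_s^\circ=\{x_0\cdots x_my_0\neq0\}$ of $X_s$.

\subsection{Completion of the proof of Theorem \ref{main}}
Suppose that $X$ has a decomposition of the diagonal. By Subsection \ref{cycles}, so does $X_s$ over $\overline K$, and hence over some finite extension $K'$ of $K$. Enlarging $K'$, we may assume that the nonempty closed set $X_s\setminus X_s^\circ$ has a $K'$-point. For every field $E\supset K'$, the class of this point generates $\CH_0(X_{s,E})$. The localization sequence then gives
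\begin{equation}\label{vanish}
\CH_0(X^\circ_{s,E})=0 .
\end{equation}

Since $k_1$ is algebraically closed, $K'=k_1((s'))$ for some uniformizer $s'$. Take $L$ and $p$ as in Proposition \ref{nonzero}. By Hensel's lemma applied to the variable $v_1$, the point $p$ lifts to a section of $\mathcal U$ over $L[[s']]$. By \eqref{vanish} with $E=L((s'))$, the generic point of this section has class zero. Specializing, we obtain $[p]=0$ in $\CH_0(U_L)$. This contradicts Proposition \ref{nonzero}. \qed

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{entropy}]
For $\bd=(d,\dots,d)$, the number $N_{\bd}(w)$ is $0$ if $w<d$ and $n+1$ otherwise. By Theorem \ref{main}, there is no decomposition of the diagonal for $m\leq n<S(m,d)$, and $X$ is rational for $n+1>3\sqrt d\,S(m,d)$. This gives both inequalities for all four notions.

If $d\geq m$, then $S(m,d)=2^m$. The bound $N\leq2^m$ of Proposition \ref{choice} then shows that $t(m,d)=2^m$. If $d\leq m$, then $S(m,d)\geq\max(m,2^d)$, so $\log(3\sqrt d)/\log S(m,d)$ tends to $0$ uniformly in $d$. The last limit follows from the standard estimate $\log_2S(m,d)=mH(\min(d/m,1/2))+O(\log m)$.
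\end{proof}

\begin{proof}[Proof of Corollary \ref{disc}]
Part (i) is Proposition \ref{top}. For (ii), and for each $I\subset\{1,\dots,m\}$, let $w_I$ be the least odd integer that is at least $|I|$. Put $d_I=\max(3,w_I)$. These $2^m$ integers form a type $\bd$. Since $d_I\geq|I|$, we have $N_{\bd}(w)\leq S(m,w)$ for all $w$, so Theorem \ref{main}(i) applies.

Half of the subsets have even size, whence $\sum_Iw_I=m2^{m-1}+2^{m-1}$. Exactly $m+1$ of the $w_I$ equal $1$. Therefore $|\bd|=(m+1)(2^{m-1}+2)$.
\end{proof}

\begin{remark}
For given $m$ and $d$, Lemma \ref{count} can be applied directly. For example, take bidegree $(3,2)$ in $\PP^6\times\PP^n$. A very general member is stably irrational for $6\leq n\leq41$. It is rational for $n\geq58$, because $59\,h(4)=12390>12376=h(11)$. The two classical bounds require $n\geq64$ and $n\geq84$. We do not know what happens for $42\leq n\leq57$.
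\end{remark}

\end{document}
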